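\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\f}{\bm{f}}
\newcommand{\g}{\bm{g}}
\newcommand{\h}{\bm{h}}
\newcommand{\vv}{\bm{v}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Rigidity for zeros of Gaussian systems]{Maximal Rigidity and a Sharp Reconstruction Threshold for the Zeros of Systems of Gaussian Analytic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what the zeros outside a ball reveal about the zeros inside it, for the invariant systems of $n$ Gaussian analytic functions in $n$ variables that arise as universal scaling limits of random polynomial systems. In $\C^n$ with $n\geq 2$, the outside zeros determine all of the zeros, and they determine the system up to a unitary matrix. This remains true if each zero is observed only with probability $p>1/n!$. The threshold is sharp: for $p<1/n!$ the conditional law of the observed zeros in a ball is equivalent to the Poisson law.

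We then prove that there is no such transition in $\R^n$. There the outside zeros determine nothing about the inside zeros, except possibly the parity of their number.
\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be $\R$ or $\C$. Our subject is the system of Gaussian analytic functions
\begin{equation}\label{GAF}
\f=(f_1,\dots,f_n):\K^n\to\K^n,\qquad f_i(x):=\sum_{\alpha\in(\mathbb{Z}_{\geq0})^n}\zeta_{i,\alpha}\frac{x^\alpha}{\sqrt{\alpha!}},
\end{equation}
where the $\zeta_{i,\alpha}$ are independent standard Gaussians over $\K$, together with its zero set $Z\subset\K^n$. This stationary point process is the universal local model for the solutions of a random polynomial system. For $\K=\C$, Bleher, Shiffman, and Zelditch \cite{BSZ} showed that its correlation functions are the scaling limits of those for Gaussian sections of the powers of any positive line bundle. For $\K=\R$, Bleher, Homma, and Roeder \cite{BHR} proved the analogous statement for the two-point function on any submanifold of $\mathbb{RP}^k$. Over both fields, two nearby zeros repel if $n=1$, are neutral if $n=2$, and attract if $n\geq3$ \cite{BHR,BSZ3}.

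The two-point function measures the influence of one zero on another. We study the joint influence of all the zeros outside a bounded set on the zeros inside it. There are two extreme possibilities. A point process $X$ is {\em maximally rigid} if, for every bounded Borel set $B$, the configuration $X\setminus B$ determines $X\cap B$. (One random object {\em determines} another if the second is almost surely a measurable function of the first.) We call $X$ {\em fully tolerant} if, for every open ball $B$, the conditional law of $X\cap B$ given $X\setminus B$ is almost surely equivalent to the law $\Pi_B$ of the Poisson process of unit intensity on $B$. Here two measures are {\em equivalent} if they have the same null sets.

\begin{thm}\label{THM:RIGID}
Let $\K=\C$ and $n\geq2$. Then $Z$ is maximally rigid. Moreover, for every bounded Borel set $B$, the configuration $Z\setminus B$ determines $\f$ up to multiplication by a constant unitary matrix.
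\end{thm}

Most of the zeros are not needed for this. Attach to the points $z\in Z$ independent labels $U_z$, uniform on $[0,1]$, and for $0<p\leq1$ let
\[
Z_p:=\{z\in Z: U_z\leq p\}.
\]
Our main result locates the value of $p$ at which reconstruction becomes possible.

\begin{thm}\label{THM:THRESHOLD}
Let $\K=\C$ and $n\geq2$.
\begin{enumerate}
\item If $p<1/n!$, then $Z_p$ is fully tolerant.
\item If $p>1/n!$, then for every bounded Borel set $B$ the configuration $Z_p\setminus B$ determines $Z$, and it determines $\f$ up to multiplication by a constant unitary matrix.
\end{enumerate}
\end{thm}

Above the threshold, the conditional law of $Z_p\cap B$ is therefore carried by the subsets of a known finite set. In $\C^5$, for instance, a random one percent of the zeros determines all the others exactly. Note that the normalized correlation functions of $Z_p$ do not depend on $p$.

In spite of the similar short-distance behavior, the real zeros lie at the opposite extreme.

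\begin{thm}\label{THM:REAL}
Let $\K=\R$ and $n\geq1$. Then $Z_p$ is fully tolerant for every $p<1$. For every open ball $B$, the conditional law of $Z\cap B$ given $Z\setminus B$ is almost surely equivalent either to $\Pi_B$ or to the restriction of $\Pi_B$ to the configurations of one parity. In particular, $Z\setminus B$ does not determine the number of zeros in $B$.
\end{thm}

For $\K=\C$ and $n=1$ the problem was solved by Ghosh and Peres \cite{GP}: the outside zeros determine the number and the sum of the inside zeros, and nothing more. They also give a proof of Hough's theorem that the whole zero set determines the function up to a phase. Ghosh and Krishnapur \cite{GK} and Kiro and Nishry \cite{KN} found Gaussian entire functions of one variable with more rigid, and even maximally rigid, zero sets, but these are not stationary. Stationary maximally rigid examples include stealthy processes and quasicrystals \cite{GL,LR2,LR3}, whose spectrum has a gap or is atomic, the zeros of certain Gaussian processes on the line \cite{LR1}, and the vertices of Poisson hyperplane tessellations \cite{KL}, whose correlations decay like the inverse of the distance. The process in Theorem \ref{THM:RIGID} has correlations that decay at a Gaussian rate \cite{BSZ}. For tolerance of point processes we refer to Holroyd and Soo \cite{HS}, and for a transition between rigidity and tolerance in perturbed lattices to Peres and Sly \cite{PS}. We know of no earlier result on these questions for the system \eqref{GAF} with $n\geq2$.

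The rigidity proofs in \cite{GK,GP,KN} use linear statistics of small variance. The mechanism here is instead related to the Cayley--Bacharach theorem \cite{EGH}. A generic system of degree $d$ has $d^n$ complex zeros, while a polynomial of degree $d$ has only about $d^n/n!$ coefficients. This suggests the threshold $1/n!$, but linear independence of the conditions imposed by the zeros need not survive the limit $d\to\infty$. We prove that it does survive in two steps. First we treat a periodic system whose zeros are permuted transitively by a group of isometries, so that a zero-one law applies. Then we transfer the result to the Gaussian system, by applying the sub-mean value inequality to a plurisubharmonic function on the space of polynomial systems.

Several ingredients are adapted from other settings. The dimension count in Section \ref{SEC:DIM} is a stationary form of Landau's density argument \cite{Landau}. Its combination with symmetry is modeled on the proof that Reed--Muller codes achieve capacity \cite{RM}. Controlling small eigenvalues by a determinant is an idea of L\"uck \cite{Luck}, and Lemma \ref{LEM:NONDEG} is a variant of a stability estimate of Nazarov and Sodin \cite{NS}. For determinantal processes, conditional laws have been linked to completeness of reproducing kernels in \cite{BQS,Ghosh}.

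\vspace{0.1in}

In Section \ref{SEC:FOCK} we state a result on Fock spaces, Theorem \ref{THM:FOCK}, on which both parts of Theorem \ref{THM:THRESHOLD} rest. Sections \ref{SEC:DIM} and \ref{SEC:PERIODIC} prepare its proof, and its two parts are proved in Sections \ref{SEC:BELOW} and \ref{SEC:ABOVE}. Section \ref{SEC:RECOVER} recovers $\f$ from $Z$, which completes the rigidity statements. Sections \ref{SEC:KACRICE} and \ref{SEC:TOLERANCE} prove the tolerance statements over both fields. Two lemmas are proved in the appendices.

\vspace{0.1in}
\noindent
{\bf Notation:} $B_R$ is the open ball of radius $R$ about the origin, and $z\cdot w=\sum z_jw_j$. A zero $x$ of $\g$ is {\em nondegenerate} if $\det D\g(x)\neq0$. The positive constants $c$ and $C$ may change from line to line. In Sections \ref{SEC:DIM}--\ref{SEC:RECOVER} we take $\K=\C$ and $n\geq2$.

\section{Invariance properties and reduction to a theorem on Fock spaces}\label{SEC:FOCK}

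For $a>0$, let $\F_a$ be the Hilbert space of entire functions $g=\sum g_\alpha z^\alpha$ on $\C^n$ with
\[
\|g\|_a^2:=\Big(\frac a\pi\Big)^n\int_{\C^n}|g(z)|^2e^{-a|z|^2}dz=\sum_\alpha|g_\alpha|^2\,\frac{\alpha!}{a^{|\alpha|}}<\infty .
\]
When $\K=\R$ we require the $g_\alpha$ to be real. For a system we put $\|\g\|_a^2=\sum\|g_i\|_a^2$. If $b<a$, the product of a polynomial and an element of $\F_b$ lies in $\F_a$. In the complex space, the unit vectors $k_w(z):=e^{az\cdot\bar w-a|w|^2/2}$ satisfy
\begin{equation}\label{PARSEVAL}
\langle g,k_w\rangle=g(w)e^{-a|w|^2/2},\qquad \|g\|_a^2=\Big(\frac a\pi\Big)^n\int_{\C^n}|\langle g,k_w\rangle|^2dw .
\end{equation}
The operator $T_wg(z):=g(z+w)e^{-az\cdot\bar w-a|w|^2/2}$ is unitary on $\F_a$ and sends $k_x$ to a unimodular multiple of $k_{x-w}$.

The system $\f$ is the standard Gaussian vector with Cameron--Martin space $\F_1^n$. Its law is therefore invariant under the operators $T_w$ with $a=1$ and $w\in\K^n$, and $Z$ is stationary. Since $E\|f_i\|_a^2=\sum a^{-|\alpha|}$, almost surely $f_i\in\F_a$ for all $a>1$. For $\K=\C$, the Kac--Rice formula gives the intensity of $Z$:
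\[
\rho=\pi^{-n}E|\det D\f(0)|^2=n!/\pi^n .
\]

For a locally finite set $S\subset\C^n$, let $V_a(S)$ be the closed span in $\F_a$ of $\{k_x:x\in S\}$, and let
\[
\cl_a(S):=\{z:k_z\in V_a(S)\}=\{z: \text{every $g\in\F_a$ that vanishes on $S$ vanishes at $z$}\}.
\]
This set increases with $S$ and decreases with $a$. The relation $z\in\cl_a(S)$ is Borel in $(z,S)$, because it says that $\dist(k_z,V_a(S\cap B_R))\to0$ as $R\to\infty$.

\begin{thm}\label{THM:FOCK}
Let $\K=\C$ and $n\geq2$.
\begin{enumerate}
\item If $0<a<1$ and $p<a^n/n!$, then almost surely $z\notin\cl_a(Z_p\setminus\{z\})$ for every $z\in Z$.
\item If $p>1/n!$ and $B$ is a bounded Borel set, then almost surely $Z=\bigcup_{a>1}\cl_a(Z_p\setminus B)$.
\end{enumerate}
\end{thm}

Part (2) is an explicit formula for $Z$ in terms of $Z_p\setminus B$. Theorem \ref{THM:RIGID} and Part (2) of Theorem \ref{THM:THRESHOLD} follow from it once we know that $Z$ determines $\f$ up to a unitary matrix, which is Proposition \ref{PROP:RECOVER}.

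To follow zeros under perturbations we use the next lemma. It holds over both fields and is proved in Appendix \ref{APP:NONDEG}.

\begin{lemma}\label{LEM:NONDEG}
There are a constant $A$ and an almost surely finite random variable $C$ with the following property. Let $x\in\K^n$, and let $\h$ be a $C^1$ map near $x$, holomorphic if $\K=\C$, such that
\[
\f(x)+\h(x)=0\quad\text{and}\quad |\h(x)|+|D\h(x)|\leq C^{-1}(1+|x|)^{-A}e^{|x|^2/2}.
\]
Then $D(\f+\h)(x)$ is invertible, and its inverse has norm at most $C(1+|x|)^Ae^{-|x|^2/2}$.
\end{lemma}

In particular, all zeros of $\f$ are nondegenerate.

\section{Dimension per unit volume}\label{SEC:DIM}

Let $P_S$ be the orthogonal projection of $\F_a$ onto $V_a(S)$. For a stationary point process $Y$ on $\C^n$, put
\[
\dim_a(Y):=\Big(\frac a\pi\Big)^nE\|P_Yk_w\|_a^2 .
\]
This does not depend on $w$, and it equals $(a/\pi)^n$ if $V_a(Y)=\F_a$ almost surely.

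\begin{lemma}\label{LEM:DIM}
The number $\dim_a(Y)$ is at most the intensity of $Y$.
\end{lemma}

\begin{proof}
Applying \eqref{PARSEVAL} to an orthonormal basis of $V_a(Y\cap B_{R+r})$ gives
\[
\Big(\frac a\pi\Big)^n\int_{B_R}\|P_{Y\cap(w+B_r)}k_w\|_a^2\,dw\leq\Big(\frac a\pi\Big)^n\int_{\C^n}\|P_{Y\cap B_{R+r}}k_w\|_a^2\,dw\leq\#(Y\cap B_{R+r}).
\]
The expectation of the first integrand does not depend on $w$. Take expectations, divide by the volume of $B_R$, let $R\to\infty$, and then let $r\to\infty$.
\end{proof}

Define $\theta_a(q)\in[0,1]$ so that $\rho\,\theta_a(q)$ is the intensity of
\[
\{z\in Z: z\notin\cl_a(Z_q\setminus\{z\})\}.
\]
It is nonincreasing in $q$ and nondecreasing in $a$. Whether $z$ belongs to this set does not depend on the label $U_z$.

\begin{lemma}\label{LEM:THETA}
For $a>0$ and $0<q<p\leq1$ we have
\begin{equation}\label{THETA1}
\dim_a(Z_p)\leq\rho\,\big(q+(p-q)\,\theta_a(q)\big)
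\end{equation}
and
\begin{equation}\label{THETA2}
\int_0^1\theta_a(q)\,dq\leq\frac{a^n}{n!}.
\end{equation}
\end{lemma}

\begin{proof}
The stationary process $Y=Z_q\cup(Z_p\setminus\cl_a(Z_q))$ satisfies $V_a(Y)=V_a(Z_p)$, and its intensity is the right side of \eqref{THETA1}. So \eqref{THETA1} follows from Lemma \ref{LEM:DIM}.

For $z\in Z$, project $k_z$ onto the orthogonal complement of $V_a(\{x\in Z:U_x<U_z\})$. Let $e_z$ be this projection, rescaled to unit length if it is nonzero. The vectors $e_z$ are pairwise orthogonal, and the points with $e_z\neq0$ have intensity $\rho\int_0^1\theta_a$. Let $Q$ be a unit cube. By \eqref{PARSEVAL}, stationarity, and Bessel's inequality,
\[
\rho\int_0^1\theta_a=\Big(\frac a\pi\Big)^nE\sum_{z\in Z\cap Q}\int_{\C^n}|\langle e_z,k_w\rangle|^2dw
=\Big(\frac a\pi\Big)^nE\int_Q\sum_{z\in Z}|\langle e_z,k_w\rangle|^2dw\leq\Big(\frac a\pi\Big)^n .
\]
(For the middle equality, tile $\C^n$ by translates of $Q$ and translate each term.) This is \eqref{THETA2}.
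\end{proof}

\section{A periodic system}\label{SEC:PERIODIC}

For $i=1,\dots,n$ let $\Lambda_i:=\sqrt\pi\,(\mathbb{Z}+\sqrt{-1}\,\mathbb{Z}+i/n)\subset\C$. These sets are disjoint, each has density $1/\pi$, and distinct points of their union are at least $\sqrt\pi/n$ apart. Put
\[
Z^*:=\bigcup_{\sigma\in S_n}\Lambda_{\sigma(1)}\times\dots\times\Lambda_{\sigma(n)} .
\]
This set has the same density $\rho$ as $Z$. Lattice translations and permutations of the coordinates generate a group that acts transitively on it. Let $Z_p^*$ be obtained by keeping each point of $Z^*$ independently with probability $p$.

\begin{lemma}\label{LEM:PERIODIC}
Let $0<a<1$ and $p<a^n/n!$. For $z\in Z^*$, the random variable $s_z:=\dist\big(k_z,V_a(Z_p^*\setminus\{z\})\big)$ is almost surely positive, and its law does not depend on $z$.
\end{lemma}

\begin{proof}
The second claim follows from transitivity. For the first, let $\mathcal{E}_z$ be the event that $z\notin\cl_b(Z_p^*\setminus\{z\})$ for some $b<a$. Adding finitely many points to $Z^*_p$ does not affect this event, since we can multiply a function by a polynomial and increase $b$ slightly. By Kolmogorov's law $\Pr(\mathcal{E}_z)\in\{0,1\}$, and by transitivity this probability is the same for all $z$. It suffices to show that it is positive for some $z$.

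Choose $b<a$ with $p<b^n/n!$. A uniformly random translate of $Z_p^*$ is stationary with intensity $p\rho<(b/\pi)^n$. By Lemma \ref{LEM:DIM}, with positive probability some nonzero $g\in\F_b$ vanishes on $Z_p^*$. Since $b<1$, Jensen's formula shows that an entire function of one variable which is $O(e^{b|w|^2/2})$ and vanishes on $\Lambda_i$ is zero. Applying this in each variable, we see that $g$ does not vanish identically on $\Lambda_1\times\dots\times\Lambda_n$. Hence one of the countably many events $\mathcal{E}_z$ has positive probability.
\end{proof}

Let $\mathcal{P}_d$ be the space of polynomials on $\C^n$ of degree at most $d$ in each variable, and let
\[
N:=n!\,d^n .
\]
Call $\g\in\mathcal{P}_d^n$ {\em regular} if it has $N$ distinct nondegenerate zeros in $\C^n$, and denote their set by $Z(\g)$. The space $\mathcal{P}_d$ embeds $(\mathbb{CP}^1)^n$ as a projective variety of degree $N$, and a linear section of such a variety has at most $N$ irreducible components \cite[Example 8.4.2]{Fulton}. So a regular system has no further zeros in $(\mathbb{CP}^1)^n$. The regular systems form an open set, and by Bertini's theorem this set contains the complement of an algebraic hypersurface.

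\begin{lemma}\label{LEM:STAR}
There are systems $\g^*\in\mathcal{P}_d^n$ and numbers $\delta=e^{-o(d)}$ such that, as $d\to\infty$:
\begin{enumerate}
\item $\|\g^*\|_1\leq e^{o(d)}$, the system $\g^*$ is regular, $Z(\g^*)\subset Z^*$, and every coordinate of every zero has modulus at most $\sqrt d+C$;
\item every $\g\in\mathcal{P}_d^n$ with $\|\g-\g^*\|_1\leq\delta$ is regular, and its zeros can be matched with those of $\g^*$ so that matched zeros are within distance $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_i$ consist of $d$ points of $\Lambda_i$ nearest to the origin, and put
\[
q_i(w):=(e/d)^{d/2}\prod_{\lambda\in A_i}(w-\lambda),\qquad g_i^*(z):=\prod_{j=1}^nq_i(z_j).
\]
At a zero of $\g^*$, each of the $n$ disjoint sets $A_i$ contains a coordinate. The zero set is thus $\bigcup_\sigma A_{\sigma(1)}\times\dots\times A_{\sigma(n)}$, and it consists of $N$ nondegenerate zeros.

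For any fixed $C$ we have, uniformly in $|w|\leq\sqrt d+C$,
\begin{equation}\label{POTENTIAL}
\log|q_i(w)|=\tfrac12|w|^2+\log\min\big(1,\dist(w,A_i)\big)+O(\sqrt d\log d).
\end{equation}
To see this, replace each $\log|w-\lambda|$ by its average over the lattice square centered at $\lambda$. The nearest $\lambda$ accounts for the second term, up to $O(1)$. Each other $\lambda$ causes an error $O(1/|w-\lambda|)$, and these errors sum to $O(\sqrt d)$. The union of the squares differs from the disc of radius $\sqrt d$ by a set of area $O(\sqrt d)$. Finally, $\frac1\pi\int_{|\lambda|<\sqrt d}\log|w-\lambda|\,d\lambda$ equals $\frac12|w|^2+\frac d2\log\frac de$ inside that disc and $d\log|w|$ outside it.

By \eqref{POTENTIAL} and Cauchy's estimate on the circle of radius $\sqrt k$, the $k$th coefficient of $q_i$ is at most $e^{o(d)}/\sqrt{k!}$ in modulus. Hence $\|\g^*\|_1\leq e^{o(d)}$.

The polydiscs of radius $r=1/(2n)$ about the zeros of $\g^*$ are disjoint. Let $w$ lie on the boundary of the one about $z$. Then $|w_j-z_j|=r$ for some $j$, and $z_j\in A_i$ for some $i$. All coordinates of $w$ are then at distance at least $r$ from $A_i$. So \eqref{POTENTIAL} gives $|g_i^*(w)|\geq2\delta e^{|w|^2/2}$ for a suitable $\delta=e^{-o(d)}$. If $\|\g-\g^*\|_1\leq\delta$, then $|\g(w)-\g^*(w)|\leq\delta e^{|w|^2/2}$ by \eqref{PARSEVAL}. By Rouch\'e's theorem in several variables, $\g$ has exactly one zero in each polydisc, counted with multiplicity.
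\end{proof}

\section{Proof of Part (1) of Theorem \ref{THM:FOCK}: below the threshold}\label{SEC:BELOW}

Fix $0<a<1$ and $p<a^n/n!$. We will prove that
\begin{equation}\label{FULLRANK}
\dim_a(Z_p)\geq p\rho .
\end{equation}
By \eqref{THETA1}, this gives $\theta_a(q)=1$ for all $q<p$. Since $p<a^n/n!$ is arbitrary and a stationary process of zero intensity is empty, Part (1) follows.

\subsection{Two plurisubharmonic functions}

For $z\in\C^n$, let $\nu(z)$ be the vector with entries $a^{|\alpha|/2}z^\alpha/\sqrt{\alpha!}$, where $0\leq\alpha_j\leq d$ for all $j$. For a finite set $Y$, let $\Gamma_d(Y)$ be the Gram matrix of the unit vectors $\nu(z)/|\nu(z)|$, $z\in Y$. Let $\Gamma(Y)$ be defined in the same way without the restriction on $\alpha$. Up to complex conjugation, $\Gamma(Y)$ is the Gram matrix of the vectors $k_z\in\F_a$. Since $a<1$, the exponential bound for the tail of a Poisson distribution gives
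\begin{equation}\label{GRAMCLOSE}
\|\Gamma_d(Y)-\Gamma(Y)\|\leq e^{-cd}
\end{equation}
for large $d$, provided that $\#Y\leq N$ and the coordinates of all points of $Y$ have modulus at most $\sqrt d+C$.

Fix $\eta>0$, and put
\[
\tau:=e^{-\eta d},\qquad L(Y):=\log\det\big(\tau I+\Gamma_d(Y)\big).
\]
For a regular system $\g$, let $\Phi(\g)$ be the mean of $L(Y)$ when $Y$ is obtained by keeping each point of $Z(\g)$ independently with probability $p$. The function $\Phi$ is unchanged when $\g$ is multiplied by a nonzero scalar, and $|\Phi|\leq\eta dN$ for large $d$. We now correct $\Phi$ so as to make it plurisubharmonic.

For $1\leq j\leq n$ and $y\in\C$, set $z_j=y$ in $\g$ and let $r_j(\g;y)$ be the resultant of the resulting $n$ polynomials on $(\mathbb{CP}^1)^{n-1}$. This resultant vanishes exactly when the polynomials have a common zero there, and it is homogeneous of degree $(n-1)!\,d^{n-1}$ in each of them \cite[Chapters 8 and 13]{GKZ}. Thus $r_j$ has degree $N/d$ in $\g$ and degree at most $N$ in $y$. If $c_j(\g)$ is the coefficient of $y^N$, then for regular $\g$
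\begin{equation}\label{RESULTANT}
r_j(\g;y)=c_j(\g)\prod_{z\in Z(\g)}(y-z_j),\qquad c_j(\g)\neq0 .
\end{equation}
Indeed, the zeros of a generic system have distinct $j$th coordinates, because pairs of points with equal $j$th coordinates form a family of dimension $2n-1$ and each pair imposes $2n$ linear conditions. This gives the identity for generic $\g$, and then for all regular $\g$ by continuity. Also $r_j(\g;\cdot)\not\equiv0$, since a regular system has finitely many zeros in $(\mathbb{CP}^1)^n$. Define
\[
W(\g):=\sum_{z\in Z(\g)}\log|\nu(z)|^2+d\sum_{j=1}^n\log|c_j(\g)|^2 .
\]

\begin{lemma}\label{LEM:PSH}
The functions $W$ and $\Phi+pW$ extend to plurisubharmonic functions on $\mathcal{P}_d^n$. With $\g^*$ and $\delta$ as in Lemma \ref{LEM:STAR}, and with $C$ independent of $d$, every $\g\in\mathcal{P}^n_d$ satisfies
\begin{equation}\label{WGROWTH}
W(\g)\leq W(\g^*)+CN\sqrt d+2nN\log^+\frac{\|\g-\g^*\|_1}{\delta}.
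\end{equation}
\end{lemma}

\begin{proof}
On the set of regular systems the zeros are locally holomorphic functions of $\g$, so $W$ is plurisubharmonic there. Let $(\epsilon_z)_{z\in Y}$ be the standard basis of $\C^Y$. Then
\[
L(Y)+\sum_{z\in Y}\log|\nu(z)|^2=\log\Big|\bigwedge_{z\in Y}\big(\nu(z),\,\sqrt\tau\,\nu(z)\otimes\epsilon_z\big)\Big|^2 ,
\]
which is plurisubharmonic in the points of $Y$. Averaging over $Y\subset Z(\g)$ shows that $\Phi+pW$ is plurisubharmonic on the set of regular systems.

We have $|\nu(z)|^2\leq e^n\prod_j\max(1,|z_j|)^{2d}$. By Jensen's formula and \eqref{RESULTANT},
\[
|c_j(\g)|\prod_{z\in Z(\g)}\max(1,|z_j|)\leq\max_{|y|=1}|r_j(\g;y)| .
\]
Consequently
\begin{equation}\label{LELONG}
W(\g)\leq C_d+2nN\log\|\g\|_1
\end{equation}
for some constant $C_d$. Both functions are therefore locally bounded above near the non-regular systems, and so they extend plurisubharmonically.

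Suppose $\|\g-\g^*\|_1\leq\delta$. The gradient of $\log|\nu(z)|^2$ has length at most $2|z|$, so by Lemma \ref{LEM:STAR} the first sum in $W(\g)$ exceeds that in $W(\g^*)$ by at most $CN\sqrt d$. The polynomial $t\mapsto c_j(\g^*+t(\g-\g^*))$ has degree at most $N/d$ and no zeros with $|t|\leq1$. Hence $|c_j(\g)|\leq2^{N/d}|c_j(\g^*)|$, and \eqref{WGROWTH} holds for such $\g$. Now let $\|\h\|_1=\delta$. The function $W(\g^*+t\h)-2nN\log|t|$ is subharmonic for $|t|>1$, and it is bounded above there by \eqref{LELONG}. The maximum principle gives \eqref{WGROWTH} in general.
\end{proof}

\subsection{Small eigenvalues for the truncated system}

Let $\f^d\in\mathcal{P}_d^n$ be obtained from \eqref{GAF} by keeping the terms with all $\alpha_j\leq d$. It is a standard Gaussian vector for the norm $\|\cdot\|_1$, and it is almost surely regular. Let $Y_d$ be obtained by keeping each point of $Z(\f^d)$ independently with probability $p$.

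\begin{proposition}\label{PROP:EIGEN}
For each fixed $\eta>0$, the number $m_d$ of eigenvalues of $\Gamma_d(Y_d)$ in $[0,e^{-\eta d}]$ satisfies $Em_d=o(d^n)$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{PHISTAR}
\Phi(\g^*)\geq-o(dN).
\end{equation}
Given $\epsilon>0$, use Lemma \ref{LEM:PERIODIC} to choose $s\in(0,1)$ with $\Pr(s_z<s)\leq\epsilon$. Let $Y=Z_p^*\cap Z(\g^*)$ and $Y'=\{z\in Y:s_z\geq s\}$. The diagonal entries of $\Gamma(Y')^{-1}$ are the numbers $\dist(k_z,V_a(Y'\setminus\{z\}))^{-2}\leq s^{-2}$. So all eigenvalues of $\Gamma(Y')$ are at least $s^2/N$. By \eqref{GRAMCLOSE} and interlacing, for large $d$ the matrix $\Gamma_d(Y)$ has at least $\#Y'$ eigenvalues that are at least $s^2/(2N)$. Since $E\#(Y\setminus Y')\leq\epsilon N$,
\[
\Phi(\g^*)=EL(Y)\geq-N\log(2N/s^2)-\epsilon\eta dN .
\]
As $\epsilon$ is arbitrary, \eqref{PHISTAR} follows.

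Let $t=d(1+\|\g^*\|_1)=e^{o(d)}$. The law of $\f^d$ is invariant under multiplication by unimodular scalars, so the sub-mean value inequality gives
\[
E(\Phi+pW)(\g^*+t\f^d)\geq(\Phi+pW)(\g^*).
\]
Since $E\log^+(t\|\f^d\|_1/\delta)=o(d)$, estimate \eqref{WGROWTH} gives $EW(\g^*+t\f^d)\leq W(\g^*)+o(dN)$. Therefore
\[
E\Phi(\f^d+\g^*/t)=E\Phi(\g^*+t\f^d)\geq\Phi(\g^*)-o(dN)\geq-o(dN).
\]
The Gaussian vectors $\f^d+\g^*/t$ and $\f^d$ are within total variation distance $\|\g^*\|_1/t\leq1/d$. As $|\Phi|\leq\eta dN$, it follows that $EL(Y_d)=E\Phi(\f^d)\geq-o(dN)$.

On the other hand, an eigenvalue $\lambda$ of $\Gamma_d(Y_d)$ contributes $\log(\tau+\lambda)$ to $L(Y_d)$. This is at most $\log2\tau$ if $\lambda\leq\tau$, and it is at most $\lambda$ in any case. The trace is at most $N$, so $L(Y_d)\leq N-m_d(\eta d-\log2)$. Hence $Em_d=o(N)$.
\end{proof}

\subsection{Proof of (\ref{FULLRANK})}

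Let $\Omega_d$ be the polydisc of radius $\sqrt d/2$ about the origin, and let $\h=\f^d-\f$. If $1<b<2$ and $|z_j|^2\leq d/3$ for all $j$, then the Cauchy--Schwarz inequality and the Poisson tail bound give
\[
|\h(z)|^2\leq\|\f\|_b^2\sum_{\max\alpha_j>d}\frac{b^{|\alpha|}|z^\alpha|^2}{\alpha!}\leq n\|\f\|_b^2\,e^{b|z|^2-cd},
\]
with $c$ independent of $b$. Take $b$ close to $1$ and use Cauchy's estimates. We find a nonrandom $c>0$ such that almost surely, for all large $d$, we have $|\h|+|D\h|\leq e^{|z|^2/2-cd}$ within distance $1$ of $\Omega_d$. By Lemma \ref{LEM:NONDEG}, the zeros of $\f+t\h$ in this region are nondegenerate for $0\leq t\leq1$, and they move with speed $|D(\f+t\h)^{-1}\h|\leq e^{-cd/2}$. Following them from $t=0$ to $t=1$ gives an injection of $Z\cap\Omega_d$ into $Z(\f^d)$ that moves each point by at most $e^{-cd/2}$.

Let $\mathcal{G}_d$ be the event that such an injection exists, so that $\Pr(\mathcal{G}_d)\to1$. On $\mathcal{G}_d$ choose one as a function of $\f$. When forming $Y_d$, keep the image of $z$ exactly when $z\in Z_p$, and treat the other zeros of $\f^d$ independently. This does not change the law of $Y_d$. In this region the entries of $\Gamma$ are Lipschitz functions of the points, with constant $O(\sqrt d)$. Together with \eqref{GRAMCLOSE}, this yields $c_0>0$ such that, on $\mathcal{G}_d$ and for large $d$, the matrix $\Gamma(Z_p\cap\Omega_d)$ is within $e^{-c_0d}$ of a principal submatrix of $\Gamma_d(Y_d)$.

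Fix $\epsilon>0$ and take $0<\eta<\min(c_0,a\epsilon^2)$. On $\mathcal{G}_d$, for large $d$, at most $m_d$ eigenvalues of $\Gamma(Z_p\cap\Omega_d)$ are less than $\tau/2$. So there is a subspace $H\subset V_a(Z_p)$ with
\[
\dim H\geq\#(Z_p\cap\Omega_d)-m_d
\]
in which every unit vector has the form $e=\sum_{z\in Z_p\cap\Omega_d}u_zk_z$ with $\sum|u_z|^2\leq2/\tau$. Let $\Omega_d'$ be the polydisc of radius $(\frac12+\epsilon)\sqrt d$. The sum has at most $N$ terms and $|\langle k_z,k_w\rangle|^2=e^{-a|z-w|^2}$, so
\[
\Big(\frac a\pi\Big)^n\int_{\C^n\setminus\Omega'_d}|\langle e,k_w\rangle|^2dw\leq\frac{2N}{\tau}\,ne^{-a\epsilon^2d}=o(1).
\]
Summing \eqref{PARSEVAL} over an orthonormal basis of $H$, we obtain on $\mathcal{G}_d$
\[
\Big(\frac a\pi\Big)^n\int_{\Omega_d'}\|P_{Z_p}k_w\|_a^2\,dw\geq(1-o(1))\big(\#(Z_p\cap\Omega_d)-m_d\big).
\]
The variables $\#(Z\cap\Omega_d)/d^n$ are uniformly integrable, since they are bounded by a constant times averages of the identically distributed counts in unit cubes. Taking expectations and using Proposition \ref{PROP:EIGEN} therefore gives
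\[
\dim_a(Z_p)\,{\rm Vol}(\Omega'_d)\geq p\rho\,{\rm Vol}(\Omega_d)-o(d^n).
\]
Thus $\dim_a(Z_p)\geq(1+2\epsilon)^{-2n}p\rho$, and \eqref{FULLRANK} follows. \qed

\section{Proof of Part (2) of Theorem \ref{THM:FOCK}: above the threshold}\label{SEC:ABOVE}

For $a>1$ we have $f_1,\dots,f_n\in\F_a$, and so $\cl_a(Z_p\setminus B)\subset Z$. For the reverse inclusion we may decrease $p$, and so we assume $1/n!<p<1$.

Let $a>1$. By Part (1) and monotonicity in $a$, we have $\theta_a(q)=1$ for all $q<1/n!$. By \eqref{THETA2} and monotonicity in $q$,
\[
\frac1{n!}+\Big(p-\frac1{n!}\Big)\theta_a(p)\leq\frac{a^n}{n!},\qquad\text{that is,}\qquad\theta_a(p)\leq\frac{a^n-1}{p\,n!-1}.
\]
The right side tends to $0$ as $a\downarrow1$. Hence the stationary process $Z\setminus\bigcup_{a>1}\cl_a(Z_p)$ has intensity zero and is almost surely empty. Finally, conditionally on $Z$, the event $Z_p\cap B=\emptyset$ has positive probability and is independent of $Z_p\setminus B$. So the same conclusion holds with $Z_p\setminus B$ in place of $Z_p$. \qed

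\section{Recovering the system from its zeros}\label{SEC:RECOVER}

\begin{proposition}\label{PROP:RECOVER}
The set $Z$ determines $\f$ up to multiplication by a constant unitary matrix.
\end{proposition}

\begin{proof}
Let $\f'$ be a copy of $\f$ that is conditionally independent of $\f$ given $Z$, with the same conditional law. We must show that $\f'=A\f$ for a unitary matrix $A$. The law of the pair $(\f,\f')$ is invariant under the operators $T_w$ with $a=1$. Let $g$ be a component of $\f'$, so that $g$ vanishes on $Z$. For $\bm c\in\C^n$ put $\h=\f-g\bm c$.

We first prove a B\'ezout inequality: the nondegenerate zeros of $\h$ have intensity at most $\rho$. For $\epsilon>0$ let
\[
u:=\log\big(\epsilon^2+e^{-|z|^2}|\h|^2\big),\qquad\varphi:=|z|^2+u=\log\big(\epsilon^2e^{|z|^2}+|\h|^2\big),\qquad M_\epsilon:=\det\Big(\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}\Big).
\]
The function $\varphi$ is plurisubharmonic, so $M_\epsilon\geq0$. The field $u$ is smooth and stationary, and its derivatives have all moments. With $\omega=dd^c|z|^2$ we have
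\[
(dd^c\varphi)^n-\omega^n=d\Big(d^cu\wedge\sum_{j=0}^{n-1}\omega^j\wedge(\omega+dd^cu)^{n-1-j}\Big).
\]
The expectation of the form in parentheses has constant coefficients, and so $EM_\epsilon=1$. If $z_0$ is a nondegenerate zero of $\h$, then as $\epsilon\to0$ the function $\varphi(z_0+\epsilon w)-\varphi(z_0)$ converges, locally in $C^2$, to $\log(1+|Gw|^2)$ with $G$ invertible. The determinant of the complex Hessian of this limit has integral $\int_{\C^n}(1+|w|^2)^{-n-1}dw=1/\rho$. Hence, for an open unit cube $Q$, the number of nondegenerate zeros in $Q$ is at most $\rho\liminf\int_QM_\epsilon$. Fatou's lemma proves the inequality.

For $z\in Z$, the determinant $\det D(\f-g\bm c)(z)$ is a polynomial in $\bm c$ that is nonzero at $\bm c=0$. So for almost every $\bm c$, almost surely all points of $Z$ are nondegenerate zeros of $\h$. They already have intensity $\rho$, so there are no others. By Fubini's theorem, almost surely the map $\f/g:\{g\neq0\}\to\C^n$ sends its set of regular points to a null set. Therefore its Jacobian vanishes identically.

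Near a point of $Z$ use $w=\f(z)$ as coordinates, and write $g=\gamma(w)$. The Jacobian of $w/\gamma(w)$ is $\gamma^{-n-1}(\gamma-w\cdot\nabla\gamma)$. Thus $\gamma=w\cdot\nabla\gamma$, so $\gamma$ is linear. By analytic continuation $g$ is a linear combination of $f_1,\dots,f_n$, and hence $\f'=A\f$ for a random matrix $A$.

The entries of the matrix $e^{-|z|^2}\f(z)\overline{\f(z)}{}^{\intercal}$ have covariances that decay at infinity, so its average over $B_R$ tends in probability to the identity. The same holds for $\f'$. Therefore $A$ is unitary.
\end{proof}

This completes the proofs of Theorem \ref{THM:RIGID} and of Part (2) of Theorem \ref{THM:THRESHOLD}.

\section{The Kac--Rice formula and perturbations that fix the outside zeros}\label{SEC:KACRICE}

From now on $\K$ is $\R$ or $\C$, and $\beta=\dim_\R\K$. Fix $0<p\leq1$, an open ball $B$, and numbers $0<a<b<1$. Write
\[
\xi:=Z_p\setminus B .
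\]
For a $C^1$ map $\h:\K^n\to\K^n$, holomorphic if $\K=\C$, put
\[
\|\h\|_*:=\sup_{x\in\K^n}\big(|\h(x)|+|D\h(x)|\big)e^{-b|x|^2/2}.
\]
By \eqref{PARSEVAL} and Cauchy's estimates, $\|\h\|_*\leq C\|\h\|_a$ on $\F_a^n$.

\begin{lemma}\label{LEM:STABLE}
Almost surely, for every $M$ there is an integer $R_0$ with $\overline B\subset B_{R_0}$ such that the following holds whenever $\|\h\|_*\leq M$ and $R\geq R_0$ is an integer. The map $\f+\h$ has no zeros on $\partial B_R$, its zeros outside $B_{R_0}$ are nondegenerate, and it has as many zeros in $B_R\setminus B_{R_0}$ as $\f$ does. Moreover,
\begin{equation}\label{SUMMABLE}
\sum_{x\in Z}\ \sup_{\|\h\|_*\leq M}|D\f(x)^{-1}D\h(x)|<\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:NONDEG}, for $0\leq t\leq1$ the zeros $x$ of $\f+t\h$ outside a large ball are nondegenerate and move with speed at most $e^{-c|x|^2}$. The expected number of points of $Z$ within distance $R^{-\beta n-1}$ of $\partial B_R$ is $O(R^{-2})$, so almost surely there are none for all large integers $R$. Hence no zero of $\f+t\h$ lies on such a sphere, and the number of zeros between two such spheres does not depend on $t$. The terms in \eqref{SUMMABLE} are at most $Ce^{-c|x|^2}$ by Lemma \ref{LEM:NONDEG}, and $E\sum_{x\in Z}e^{-c|x|^2}<\infty$.
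\end{proof}

Suppose that $\|\h\|_*<\infty$ and that $\h$ vanishes on $\xi$. We call $\f+\h$ {\em admissible} if its zeros in $\K^n$ are nondegenerate, none of them lies on $\partial B$, and, in the case $p=1$, its only zeros outside $B$ are the points of $\xi$. Almost surely $\f$ is admissible. By Lemma \ref{LEM:STABLE} and the implicit function theorem, admissibility is an open condition on such $\h$ in the norm $\|\cdot\|_*$.

For a set $S\subset\K^n$, let $Q_S$ be the orthogonal projection of $\F_a^n$ onto the subspace of systems that vanish on $S$.

\begin{proposition}\label{PROP:SHIFT}
Fix $\vv\in\F_a^n$ and let $\h=Q_\xi\vv$. Let $\mathcal{S}$ be a Borel set of pairs consisting of an entire system and a configuration.
\begin{enumerate}
\item If $\Pr((\f,\xi)\in\mathcal{S})=0$, then $\Pr\big((\f+\h,\xi)\in\mathcal{S}\text{ and $\f+\h$ is admissible}\big)=0$.
\item If $\Pr((\f+\h,\xi)\in\mathcal{S})=0$, then $\Pr\big((\f,\xi)\in\mathcal{S}\text{ and $\f-\h$ is admissible}\big)=0$.
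\end{enumerate}
\end{proposition}

\begin{proof}
For a tuple $\bm x=(x^1,\dots,x^k)$ of distinct points, the Gaussian vector $(\f(x^1),\dots,\f(x^k))$ is nondegenerate. Let $\pi(\bm x)$ be its density at $0$, and let $E_{\bm x}$ denote expectation conditioned on its vanishing. The Kac--Rice formula states that for Borel $\Theta\geq0$,
\[
E\sum_{\bm x\in Z^k\text{ distinct}}\Theta(\f,\bm x)=\int E_{\bm x}\Big[\Theta(\f,\bm x)\prod_{i=1}^k|\det D\f(x^i)|^\beta\Big]\pi(\bm x)\,d\bm x .
\]
See \cite[Theorem 6.4]{AW} for continuous weights. Both sides are integrals of $\Theta$ against measures that are finite over compact sets of distinct tuples, so the identity extends to Borel weights.

Let $\xi_R=\xi\cap B_R$, and let $\mathcal{N}_R(\g)$ be the number of zeros of $\g$ in $B_R\setminus B$. Summing over the possible values of $\xi_R$ gives, for Borel $\Psi\geq0$,
\begin{equation}\label{KACRICE}
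E\Psi(\f,\xi_R)=\sum_{k\geq0}\frac1{k!}\int_{(B_R\setminus B)^k}E_{\bm x}\big[\Psi(\f,\bm x)\,w(\f,\bm x)\big]\pi(\bm x)\,d\bm x,
\end{equation}
where $w(\g,\bm x)=p^k(1-p)^{\mathcal{N}_R(\g)-k}\prod_i|\det D\g(x^i)|^\beta$ and $0^0=1$. For fixed $\bm x$, the system $\bm u=Q_{\bm x}\vv$ lies in $\F_1^n$ and vanishes at $\bm x$. It therefore belongs to the Cameron--Martin space of the conditioned law, and
\[
E_{\bm x}\big[\Psi(\f+\bm u,\bm x)\,w(\f,\bm x)\big]=E_{\bm x}\big[\Psi(\f,\bm x)\,w(\f-\bm u,\bm x)\,e^{\beta\,{\rm Re}\langle\f,\bm u\rangle_1-\beta\|\bm u\|_1^2/2}\big].
\]
The pairing $\langle\f,\bm u\rangle_1$ is continuous in $\bm u\in\F_a^n$, because $\f\in\F_{1/a}^n$. Put $\h_R=Q_{\xi_R}\vv$. We discard the part of the last expectation where $w(\f,\bm x)=0$ and apply \eqref{KACRICE} on both sides. This gives
\[
E\Psi(\f+\h_R,\xi_R)\geq E\big[\Psi(\f,\xi_R)J_R\big],
\]
where
\[
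J_R=e^{\beta\,{\rm Re}\langle\f,\h_R\rangle_1-\beta\|\h_R\|_1^2/2}\ (1-p)^{\mathcal{N}_R(\f-\h_R)-\mathcal{N}_R(\f)}\prod_{x\in\xi_R}\big|\det\big(I-D\f(x)^{-1}D\h_R(x)\big)\big|^\beta .
\]

Let $R\to\infty$ through the integers. The projections $Q_{\xi_R}$ decrease to $Q_\xi$, so $\h_R\to\h$ in $\F_a^n$. Give entire systems the topology of locally uniform convergence and configurations the vague topology. With $J=\liminf J_R$, Fatou's lemma yields
\begin{equation}\label{DOMINATION}
E\Psi(\f+\h,\xi)\geq E\big[\Psi(\f,\xi)J\big]
\end{equation}
for bounded continuous $\Psi\geq0$. This is an inequality between two finite measures on a Polish space, so it holds for all Borel $\Psi\geq0$.

We claim that $J>0$ when $\f-\h$ is admissible. The first factor of $J_R$ has a positive limit. So does the product, by \eqref{SUMMABLE} and the nondegeneracy of $\f-\h$ on $\xi$. By Lemma \ref{LEM:STABLE} and the implicit function theorem, the exponent of $1-p$ equals $\mathcal{N}_{R_0}(\f-\h)-\mathcal{N}_{R_0}(\f)$ for all large $R$. This number is finite, and it is zero if $p=1$. The claim follows.

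Part (2) is now \eqref{DOMINATION} with $\Psi=1_{\mathcal S}$. For Part (1), apply \eqref{DOMINATION} to $-\vv$ with $\Psi(\g,\xi)=1_{\mathcal S}(\g+Q_\xi\vv,\xi)$.
\end{proof}

\section{Proofs of Part (1) of Theorem \ref{THM:THRESHOLD} and of Theorem \ref{THM:REAL}: tolerance}\label{SEC:TOLERANCE}

In the real case, the following lemma takes the place of Theorem \ref{THM:FOCK}. It is proved in Appendix \ref{APP:REAL}.

\begin{lemma}\label{LEM:REAL}
Let $\K=\R$. Almost surely, for every $a>0$ and $x_0\in\R^n$ there is a function in $\F_a$ that vanishes on $Z\setminus\{x_0\}$ and has any prescribed real value and gradient at $x_0$.
\end{lemma}

Assume that $\K=\R$, or that $\K=\C$, $n\geq2$, and $p<1/n!$. Choose $0<a'<a<b<1$, with $p<(a')^n/n!$ in the complex case. Let $\mathcal{I}$ be the space of functions in $\F_a$ that vanish on $\xi$. By Part (1) of Theorem \ref{THM:FOCK} or by Lemma \ref{LEM:REAL}, for each $z\in Z$ some function in $\F_{a'}$ vanishes on $Z_p\setminus\{z\}$ but not at $z$. Multiplying these functions by polynomials, we find that almost surely:
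\begin{enumerate}
\item[(I1)] elements of $\mathcal{I}$ take arbitrary values on $Z\cap B$;
\item[(I2)] there is $g_0\not\equiv0$ whose polynomial multiples all lie in $\mathcal{I}$. Hence elements of $\mathcal{I}$ take arbitrary values and gradients on any finite set that avoids the null set $\{g_0=0\}$.
\end{enumerate}
Let $\mathcal{V}_l$ be the space of polynomial systems over $\K$ of degree at most $l$, with Lebesgue measure. The union of the spaces $Q_\xi\mathcal{V}_l$ is dense in $\mathcal{I}^n$. So, for each finite set in (I1) or (I2), the interpolation can be done within $Q_\xi\mathcal{V}_l$ once $l$ is large.

We compare the law of $(Z_p\cap B,\xi)$ with the product of $\Pi_B$ and the law of $\xi$. The statements about conditional laws then follow by disintegration. Fix $k\geq0$ and a Borel set $\mathcal{A}$ of pairs $(\bm y,\xi)$, where $\bm y$ is a $k$-point subset of $B$, and write $\mathcal{A}_\xi$ for its sections. On $k$-point sets, $\Pi_B$ is equivalent to Lebesgue measure. Let $\mathcal{S}$ be the set of pairs $(\g,\xi)$ such that some $k$ nondegenerate zeros of $\g$ form an element of $\mathcal{A}_\xi$.

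\subsection{Absolute continuity}\label{SUBSEC:AC}

Suppose that $\mathcal{A}_\xi$ is almost surely null. We show that $\Pr((\f,\xi)\in\mathcal{S})=0$, which implies $\Pr((Z_p\cap B,\xi)\in\mathcal{A})=0$. This is clear for $k=0$, so let $k\geq1$.

Let $O_l$ be the open set of $\bm y\in B^k$ for which $\vv\mapsto(Q_\xi\vv)|_{\bm y}$ maps $\mathcal{V}_l$ onto $\K^{nk}$. Define $\mathcal{S}_l\subset\mathcal{S}$ by requiring also that the $k$ zeros form a point of $O_l$. By (I1), it is enough to treat each $\mathcal{S}_l$.

For fixed $(\f,\xi)$, the set
\[
\{(\bm y,\vv)\in O_l\times\mathcal{V}_l:(\f+Q_\xi\vv)|_{\bm y}=0\}
\]
is a smooth affine bundle over $O_l$, and its total space has the same dimension as $\mathcal{V}_l$. The part lying over $\mathcal{A}_\xi$ is null, so its projection to $\mathcal{V}_l$ is null. By Fubini's theorem, $\Pr((\f+Q_\xi\vv,\xi)\in\mathcal{S}_l)=0$ for almost every $\vv\in\mathcal{V}_l$. Choose a sequence of such vectors $\vv_j\to0$. Almost surely $\f-Q_\xi\vv_j$ is admissible for large $j$. Part (2) of Proposition \ref{PROP:SHIFT} now gives $\Pr((\f,\xi)\in\mathcal{S}_l)=0$.

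\subsection{The converse for $p<1$}\label{SUBSEC:CONVERSE}

Suppose that $\Pr((Z_p\cap B,\xi)\in\mathcal{A})=0$. Given $(\f,\xi)$, each subset of $Z\cap B$ equals $Z_p\cap B$ with positive probability. Hence $\Pr((\f,\xi)\in\mathcal{S})=0$. By Part (1) of Proposition \ref{PROP:SHIFT} and Fubini's theorem, almost surely
\begin{equation}\label{NULLSET}
\{\vv\in\mathcal{V}_l:\ \f+Q_\xi\vv\text{ is admissible and }(\f+Q_\xi\vv,\xi)\in\mathcal{S}\}\quad\text{is null for every }l.
\end{equation}

For almost every $\vv\in\mathcal{V}_l$, the system $\f+Q_\xi\vv$ is admissible. Indeed, let $Y$ be the common zero set of the elements of $Q_\xi\mathcal{V}_l$. Off $Y$, the map $(x,\vv)\mapsto(\f+Q_\xi\vv)(x)$ is a submersion in $\vv$. By Sard's theorem, for almost every $\vv$ the zeros off $Y$ are nondegenerate and avoid $\partial B$. The zeros on $Y$ are zeros of $\f$, and at each of these countably many points the Jacobian is a polynomial in $\vv$ that is nonzero at $\vv=0$.

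Consider a sample for which $\mathcal{A}_\xi$ is not null. Choose a tuple $\bm y$ of distinct points of $B\setminus\{g_0=0\}$ such that every neighborhood of $\bm y$ meets $\mathcal{A}_\xi$ in positive measure. By (I2), for large $l$ we have $\bm y\in O_l$, and there is $\vv_0\in\mathcal{V}_l$ such that the points of $\bm y$ are nondegenerate zeros of $\f+Q_\xi\vv_0$. By the implicit function theorem these zeros continue to zeros $\bm y(\vv)$ of $\f+Q_\xi\vv$, and $\vv\mapsto\bm y(\vv)$ is a submersion near $\vv_0$. Thus $\bm y(\vv)\in\mathcal{A}_\xi$ for a set of $\vv$ of positive measure, contrary to \eqref{NULLSET}. So $\mathcal{A}_\xi$ is almost surely null.

This proves Part (1) of Theorem \ref{THM:THRESHOLD}, and Theorem \ref{THM:REAL} for $p<1$. \qed

\subsection{The real case with $p=1$}

Now we must move the zeros in $B$ without creating new zeros anywhere.

\begin{lemma}\label{LEM:TOPOLOGY}
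Let $\K=\R$ and $p=1$. Almost surely, for every finite set $\bm y\subset B$ with $\#\bm y\equiv\#(Z\cap B)\pmod 2$, there is a polynomial system $\vv_0$ such that $\f+Q_\xi\vv_0$ is admissible and has zero set $\xi\cup\bm y$.
\end{lemma}

\begin{proof}
We first find a smooth compactly supported map $\bm\phi$ such that $\f+\bm\phi$ has zero set $\xi\cup\bm y$, with all zeros nondegenerate. Take a large ball $B'\supset\overline B$ with no zeros of $\f$ on its boundary, and let $S=\bm y\cup(\xi\cap B')$. If $n=1$, the parity assumption allows us to join the values of $\f$ near the two ends of $B'$ by a function with simple zeros exactly on $S$.

Let $n\geq2$. The zeros of $\f$ with either sign of the Jacobian have positive intensity, by the symmetry $f_1\mapsto-f_1$. The stationary Gaussian field $e^{-|x|^2/2}\f(x)$ has decaying covariance and so is ergodic. Hence both signs occur infinitely often. For large $B'$, the degree of $\f/|\f|$ on $\partial B'$ therefore has absolute value at most $\#S$, and it has the parity of $\#S$. Assign signs to the points of $S$ whose sum is this degree. On a small ball about each point, take an invertible affine map that vanishes there and has the assigned orientation. By Hopf's extension theorem, these maps and the restriction of $\f$ to a neighborhood of $\partial B'$ extend to a smooth map with no other zeros in $B'$. This defines $\bm\phi$. It vanishes on $\xi$, and $\f+\bm\phi$ is admissible.

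Next we approximate $\bm\phi$. By Lemma \ref{LEM:REAL}, at each point outside $\xi$ some element of $\mathcal{I}\cap\F_{a'}$ is nonzero, and at each point of $\xi$ some $n$ elements of $\mathcal{I}\cap\F_{a'}$ form local coordinates. By Hadamard's lemma and a partition of unity, each component of $\bm\phi$ is a finite sum $\sum\psi_jg_j$ with $\psi_j\in C_c^\infty(\R^n)$ and $g_j\in\mathcal{I}\cap\F_{a'}$. Truncating the Fourier transform of $\psi_j$ to a large ball approximates $\psi_j$, uniformly in $C^1(\R^n)$, by a real entire function of exponential type. The product of such a function with $g_j$ lies in $\mathcal{I}$. So $\bm\phi$ is a limit in $\|\cdot\|_*$ of elements of $\mathcal{I}^n$, and hence of systems $Q_\xi\vv$ with $\vv$ polynomial.

By Lemma \ref{LEM:REAL} and multiplication by polynomials, $\bm y\in O_l$ for some $l$. Adding small elements of $Q_\xi\mathcal{V}_l$, we may therefore arrange that the approximations agree with $\bm\phi$ on $\bm y$. For a sufficiently close approximation, $\f+Q_\xi\vv$ is admissible and has exactly $\#\bm y$ zeros in $B$. These are the points of $\bm y$.
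\end{proof}

Call $k$ {\em allowed} for $\xi$ if $\Pr\big(\#(Z\cap B)\equiv k\ ({\rm mod}\ 2)\mid\xi\big)>0$. Suppose that $\Pr((Z\cap B,\xi)\in\mathcal{A})=0$. We claim that almost surely either $k$ is not allowed or $\mathcal{A}_\xi$ is null.

Redefine $\mathcal{S}$ as the set of pairs $(\g,\xi)$ such that the set of all nondegenerate zeros of $\g$ in $B$ belongs to $\mathcal{A}_\xi$. Then $\Pr((\f,\xi)\in\mathcal{S})=0$, so \eqref{NULLSET} holds again. If the claim fails, then with positive probability $\mathcal{A}_\xi$ is not null and $\#(Z\cap B)\equiv k\pmod2$. For such a sample choose $\bm y$ as in Subsection \ref{SUBSEC:CONVERSE} and $\vv_0$ as in Lemma \ref{LEM:TOPOLOGY}, and take $l$ large. For $\vv\in\mathcal{V}_l$ near $\vv_0$, the system $\f+Q_\xi\vv$ is admissible and its zeros in $B$ are exactly $\bm y(\vv)$. As before, this contradicts \eqref{NULLSET}.

Together with Subsection \ref{SUBSEC:AC}, the claim shows that the conditional law of $Z\cap B$ is equivalent to the restriction of $\Pi_B$ to the allowed cardinalities. This completes the proof of Theorem \ref{THM:REAL}. \qed

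\vspace{0.1in}
Our arguments leave two points undecided.

\begin{question}
For $\K=\C$ and $n\geq2$, does $Z_p$ determine $Z$ when $p=1/n!$? For $\K=\R$, does $Z\setminus B$ determine the parity of $\#(Z\cap B)$?
\end{question}

\appendix

\section{Proof of Lemma \ref{LEM:NONDEG}}\label{APP:NONDEG}

Let $m=\dim_\R\K^n$, and take $T_x$ with $a=1$. Then
\[
T_x\f(0)=e^{-|x|^2/2}\f(x),\qquad D(T_x\f)(0)=e^{-|x|^2/2}\big(D\f(x)-\f(x)\bar x^{\intercal}\big).
\]
Write $\sigma$ for the smallest singular value of a matrix, and put
\[
\lambda(x):=|T_x\f(0)|+\sigma\big(D(T_x\f)(0)\big).
\]
This field is stationary, because $T_{x+y}$ is a unimodular multiple of $T_yT_x$. The entries of $\f(0)$ and $D\f(0)$ are independent standard Gaussians. If $\sigma(D\f(0))\leq\epsilon$, then some row of $D\f(0)$ is within $\sqrt n\,\epsilon$ of the span of the others. Hence $\Pr(\lambda(0)\leq\epsilon)\leq C\epsilon^{m+1}$. It follows that
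\[
I:=\int_{\K^n}(1+|x|)^{-m-1}\lambda(x)^{-m-1/2}dx
\]
has finite expectation and is almost surely finite.

The Lipschitz constant of $\lambda$ on a ball of fixed radius has finite expectation, and its law does not depend on the center. By Markov's inequality and the Borel--Cantelli lemma, almost surely $\lambda$ is Lipschitz on every ball $x+B_1$ with constant $\ell(x)=C(1+|x|)^{m+1}$, where $C\geq1$ is random. If $\lambda(x)\leq\epsilon\leq1$, then $\lambda\leq2\epsilon$ on the ball of radius $\epsilon/\ell(x)$ about $x$, and so
\[
I\geq c\,(1+|x|)^{-m-1}\ell(x)^{-m}\epsilon^{-1/2}.
\]
Thus $\lambda(x)\geq c_1(1+|x|)^{-A_0}$ for all $x$, with $A_0=2(m+1)^2$ and a random $c_1>0$.

Now suppose that $\f(x)+\h(x)=0$ and $|\h(x)|+|D\h(x)|\leq\epsilon e^{|x|^2/2}$. Then $|T_x\f(0)|\leq\epsilon$, and
\[
e^{-|x|^2/2}\sigma\big(D(\f+\h)(x)\big)\geq\lambda(x)-(2+|x|)\epsilon .
\]
The right side is at least $\lambda(x)/2$ when $\epsilon\leq\frac14c_1(1+|x|)^{-A_0-1}$. The lemma follows with $A=A_0+1$. \qed

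\section{Interpolation on the real zero set}\label{APP:REAL}

We prove Lemma \ref{LEM:REAL} by the standard method of singular weights; compare \cite{BOC}. We use two published results.

First, if a smooth centered Gaussian field $\R^n\to\R^n$ has nondegenerate jets of all orders at each point, then the number of its zeros in a compact set has finite moments of all orders \cite{AL,GS}. Write $\langle z\rangle=(1+|z|^2)^{1/2}$. By this result, stationarity, and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{LOCALCOUNT}
\#\big(Z\cap(x+B_1)\big)\leq C\langle x\rangle^{1/2}\quad\text{for all }x\in\R^n .
\end{equation}
Second, we use H\"ormander's theorem \cite[Theorem 4.4.2]{Hormander}. If $\varphi$ is plurisubharmonic on $\C^n$ and $\gamma$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\gamma|^2e^{-\varphi}<\infty$, then $\bar\partial u=\gamma$ has a solution with $\int|u|^2e^{-\varphi}\langle z\rangle^{-4}<\infty$.

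Let $\chi\leq0$ be a function on $\C^n$ that is supported in the unit ball, smooth away from $0$, and equal to $(n+1)\log|z|^2$ near $0$. Let $S=Z\cup\{x_0\}$, and put
\[
\varphi(z):=\sum_{x\in S}\chi(z-x)+M\langle z\rangle^{1/2}\langle{\rm Im}\,z\rangle+M'\log\langle z\rangle+\frac a2|z|^2 .
\]
By \eqref{LOCALCOUNT}, the complex Hessian of the sum is at least $-C\langle z\rangle^{1/2}$ on the tube $|{\rm Im}\,z|\leq1$, and it vanishes off the tube. The complex Hessian of $\langle{\rm Im}\,z\rangle$ is positive everywhere and uniformly positive on the tube. That of $\langle z\rangle^{1/2}\langle{\rm Im}\,z\rangle$ is $\langle z\rangle^{1/2}$ times this Hessian, plus $O(\langle z\rangle^{-1/2})$. So for large $M$ the first two terms of $\varphi$ together have complex Hessian at least $-CM\langle z\rangle^{-1/2}$. The last term compensates for this outside a compact set, and the third term does so on that compact set if $M'$ is large. Then $\varphi$ is plurisubharmonic, and $\varphi+4\log\langle z\rangle\leq a|z|^2+C$.

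Let $P$ be the affine function with the prescribed value and gradient at $x_0$. Let $\psi\in C_c^\infty(\C^n)$ equal $1$ near $x_0$ and vanish near $S\setminus\{x_0\}$. Solve $\bar\partial u=P\,\bar\partial\psi$ by H\"ormander's theorem. Near each $x\in S$, the function $u$ is holomorphic and $|u|^2|z-x|^{-2n-2}$ is integrable. So $u$ and its gradient vanish on $S$. The function $g=\psi P-u$ is entire, satisfies $\|g\|_a<\infty$, vanishes on $Z\setminus\{x_0\}$, and has the prescribed value and gradient at $x_0$. The same is true of $\frac12\big(g(z)+\overline{g(\bar z)}\big)$, which has real coefficients. \qed

\end{document}
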